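\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\lto}{\longrightarrow}
\newcommand{\D}{\mathrm{D}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\num}{\mathrm{num}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
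\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\id}{id}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\title{Central charges and numerical equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety, and let $Z\colon K_0(X)\to\bbC$ be the central charge of a Bridgeland stability condition on $X$. We assume neither local finiteness nor a support property.

We show that $Z$ always factors through algebraic equivalence. In particular, every stability condition on a curve or a surface is numerical. Over $\bbC$ the same conclusion holds for uniruled threefolds and rationally connected fourfolds. It also holds for threefolds dominated by a product of curves, where cycles modulo algebraic equivalence can have infinite rank.

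The results apply to admissible subcategories as well. In all these cases the space of locally finite stability conditions, taken with respect to the whole Grothendieck group, is finite dimensional.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$, and let $\cT$ be an admissible subcategory of its bounded derived category $\D(X)$. A stability condition on $\cT$, as defined by Bridgeland \cite[Definition 1.1]{Br}, consists of a slicing $\cP$ and a compatible homomorphism
\[
  Z\colon K_0(\cT)\lto \bbC\,,
\]
the central charge. It is \emph{numerical} if $Z$ vanishes on the kernel of the Euler form.

The group $K_0(X)$ has uncountable rank already for a complex curve of positive genus, so Bridgeland's deformation theorem allows spaces of stability conditions of infinite dimension. For this reason one restricts attention to numerical conditions, or fixes in advance a quotient of $K_0(X)$ of finite rank; see \cite[\S 1]{Br}, \cite[\S 2.3]{Toda}, \cite{MS}. This raises the question of whether anything is lost: \emph{is every stability condition numerical?} To our knowledge the question has been open even for surfaces. We prove:

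\begin{theorem}\label{Main}
Every stability condition on $\cT$ is numerical in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $\dim X\le 2$;
\item $X$ is an abelian threefold or a product of three curves;
\item $k=\bbC$ and $X$ is a threefold which is uniruled or dominated by a product of curves;
\item $k=\bbC$ and $X$ is a rationally connected fourfold.
\end{enumerate}
\end{theorem}

Here ``dominated'' refers to a dominant rational map, and no finiteness hypothesis is placed on the stability condition. The list contains all K3 surfaces, the complex Fermat quintic threefold, all complex Fano varieties of dimension at most four, and the Kuznetsov components of complex cubic fourfolds.

Theorem \ref{Main} rests on three statements valid in every dimension, Theorems \ref{thm:bounded}, \ref{thm:alg} and \ref{thm:curves}. For $E,F\in\D(X)$ put
\[
  \norm{E}_F=\sum_i \dim_k \HH^i(X,E\otimes F)\,.
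\]
Call a homomorphism $\lambda\colon K_0(X)\to\bbC$ \emph{bounded} if there are $F\in\D(X)$ and $c>0$ such that $\abs{\lambda(E)}\le c\,\norm{E}_F$ for all $E\in\D(X)$. Let $\pi\colon\D(X)\to\cT$ be the left adjoint of the inclusion.

\begin{theorem}\label{thm:bounded}
If $Z$ is the central charge of a stability condition on $\cT$, then $Z\circ\pi$ is bounded.
\end{theorem}

The estimate is a form of the comparison between mass and complexity due to Dimitrov--Haiden--Katzarkov--Kontsevich \cite{DHKK} and Ikeda \cite{Ik}. We include a proof because we need it without any hypothesis on the stability condition.

Identify $K_0(X)_\bbQ$ with the rational Chow group $\CH(X)$ by the Chern character. We say that a class is \emph{negligible} if every bounded homomorphism vanishes on it, and we write $N(X)\subset\CH(X)$ for the subspace of such classes.

\begin{theorem}\label{thm:alg}
The subspaces $N(X)$ are preserved by all correspondences, and
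\[
  \CH(X)_{\alg}\subset N(X)\subset \CH(X)_{\num}\,.
\]
\end{theorem}

Thus every central charge factors through algebraic equivalence, which settles the question in dimension at most two. In dimension three the two outer terms differ: for a very general principally polarized complex abelian threefold their quotient has infinite dimension \cite{No}. There are then many non-numerical homomorphisms $K_0(X)\to\bbC$ which are constant in algebraic families. The next result excludes them.

\begin{theorem}\label{thm:curves}
Suppose that $X$ is an abelian variety or a product of curves, or that $k=\bbC$ and $X$ is dominated by a product of curves. Then every numerically trivial one-cycle on $X$ is negligible.
\end{theorem}

The proof compares two rates of growth. Multiplication by $n$ on an abelian variety increases the cohomology of a one-dimensional sheaf by a factor of order $n^2$. On the numerically trivial part of its cycle, it acts with eigenvalues $n^3,n^4,\dots$.

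There is earlier work on both sides of the problem. For curves of genus at most one, Gorodentsev--Kuleshov--Rudakov \cite{GKR} describe the bounded t-structures directly, using the classification of sheaves. The inequality opposite to ours, which bounds cohomology by mass, is the mass--Hom bound of Halpern-Leistner--Robotis \cite{HLR}; see \cite{GRRZ} for recent work on its relation with the support property of numerical conditions. On the side of cycles, Theorem \ref{thm:alg} parallels the theorem of Voevodsky \cite{Voe} and Voisin \cite{Voi} that algebraically trivial cycles are smash-nilpotent. Theorem \ref{thm:curves} parallels results of Kahn--Sebastian \cite{KS} and Sebastian \cite{Se}, and we pass from abelian varieties to other varieties by reductions of the same kind as theirs. Nilpotence itself plays no role in our arguments.

We do not settle the question for all $X$. For example, our method does not decide it for a very general quintic threefold. For abelian varieties of dimension at least four, it only reduces the question to a conjecture of Beauville (Remark \ref{rem:beauville}).

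\subsection*{Organization}
Section \ref{sec:prelim} collects the facts we need on stability conditions and generators. Theorems \ref{thm:bounded} and \ref{thm:alg} are proved in section \ref{sec:bounded}, and Theorem \ref{thm:curves} in section \ref{sec:abelian}. Section \ref{sec:diagonal} completes the proof of Theorem \ref{Main}. The consequences for spaces of stability conditions are in section \ref{sec:stab}, together with a partial converse to Theorem \ref{thm:bounded}.

\subsection*{Notations}
Varieties and curves are smooth, projective and connected unless otherwise stated. All functors are derived. Chow groups have rational coefficients; $\CH_e$ and $\CH^p$ denote the parts of dimension $e$ and codimension $p$. The subscripts $\alg$ and $\num$ indicate algebraically and numerically trivial classes. A correspondence from $Y$ to $X$ is any class $\Gamma\in\CH(Y\times X)$, acting by $\Gamma_*\gamma=p_{X*}(p_Y^*\gamma\cdot\Gamma)$. By the projection formula, correspondences preserve numerically trivial classes. A homomorphism $K_0(X)\to\bbC$ is also viewed as a $\bbQ$-linear map on $\CH(X)$.

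\section{Stability conditions and generators}\label{sec:prelim}

\subsection{Two hearts}\label{sec:hearts}
Let $(Z,\cP)$ be a stability condition on $\cT$. A nonzero object $E$ of $\cP(\phi)$ has $Z(E)\in\bbR_{>0}\,e^{i\pi\phi}$. For every real $\theta$, the extension closure $\cP(\theta,\theta+1]$ of the categories $\cP(\phi)$ with $\theta<\phi\le\theta+1$ is the heart of a bounded t-structure \cite[\S 3]{Br}. Hence
\begin{equation}\label{eq:positive}
  \operatorname{Im}Z\ge 0 \ \text{ on }\ \cP(0,1]\,,\qquad
  \operatorname{Re}Z\ge 0 \ \text{ on }\ \cP(-\tfrac12,\tfrac12]\,.
\end{equation}
This is the only property of stability conditions used in the proof of Theorem \ref{Main}.

\subsection{Generators}\label{sec:generators}
A full subcategory of $\D(X)$ is \emph{thick} if it is closed under shifts, cones and direct summands. An object \emph{generates} $\D(X)$ if it lies in no proper thick subcategory. By Orlov's theorem \cite[Theorem 4]{Or}, if $L$ is very ample on $X$, then
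\begin{equation}\label{eq:generator}
  G=\cO_X\oplus L\oplus\dots\oplus L^{\dim X}
\end{equation}
generates $\D(X)$.

\begin{lemma}\label{lem:generator}
Let $G$ be as in \eqref{eq:generator}.
\begin{enumerate}
\item\label{item:box} The object $G\boxtimes G$ generates $\D(X\times X)$.
\item\label{item:compare} For each $F\in\D(X)$ there is $c>0$ such that $\norm{E}_F\le c\,\norm{E}_G$ for all $E\in\D(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Orlov's theorem in each variable in turn. It shows that the thick subcategory generated by $G\boxtimes G$ contains $F\boxtimes F'$ for all $F,F'\in\D(X)$. In particular it contains all powers of the very ample bundle $L\boxtimes L$. Orlov's theorem on $X\times X$ now gives (\ref{item:box}).

For fixed $E$, the number $\norm{E}_F$ is invariant under shifts of $F$, additive on direct sums, and subadditive on exact triangles. So the objects $F$ satisfying (\ref{item:compare}) form a thick subcategory, and it contains $G$.
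\end{proof}

Boundedness can therefore be tested with $F=G$, for any very ample $L$.

\section{Bounded homomorphisms and correspondences}\label{sec:bounded}

\subsection{Homomorphisms which are nonnegative on a heart}

\begin{proposition}\label{prop:heart}
Let $\cA$ be the heart of a bounded t-structure on $\cT$. If a homomorphism $\lambda\colon K_0(\cT)\to\bbR$ is nonnegative on the objects of $\cA$, then $\lambda\circ\pi$ is bounded.
\end{proposition}

\begin{proof}
Write $H^i_\cA\colon\cT\to\cA$ for the cohomology functors. For $E\in\D(X)$ define
\[
  \mu(E)=\sum_i\lambda\bigl(H^i_\cA(\pi E)\bigr)\,.
\]
This is a finite sum of nonnegative terms, and the corresponding alternating sum is $\lambda(\pi E)$. Hence
\begin{equation}\label{eq:mu}
  \abs{\lambda(\pi E)}\le\mu(E)\,.
\end{equation}
The function $\mu$ is invariant under shifts and additive on direct sums. In particular it does not increase on passing to a direct summand.

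It is also subadditive on triangles. Indeed, let $A'\to A\to A''$ be exact at $A$ in $\cA$. Then $A$ is an extension of a subobject of $A''$ by a quotient of $A'$. Since $\lambda$ is additive and nonnegative, $\lambda(A)\le\lambda(A')+\lambda(A'')$. Applying this to the long exact sequence of a triangle $E'\to E\to E''$ gives $\mu(E)\le\mu(E')+\mu(E'')$.

For $K\in\D(X\times X)$ let $\Phi_K(E)=p_{2*}(p_1^*E\otimes K)$. Fix $G$ as in \eqref{eq:generator}. Consider the kernels $K$ for which there is a constant $c_K$ with
\[
  \mu(\Phi_K(E))\le c_K\,\norm{E}_G\qquad\text{for all }E\in\D(X)\,.
\]
By the properties of $\mu$ just established, these kernels form a thick subcategory. It contains $G\boxtimes G$, because
\[
  \Phi_{G\boxtimes G}(E)\cong\bigoplus_i\HH^i(X,E\otimes G)\otimes_kG[-i]\,,
\]
and so $\mu(\Phi_{G\boxtimes G}(E))=\mu(G)\,\norm{E}_G$. By Lemma \ref{lem:generator}(\ref{item:box}) it contains the structure sheaf of the diagonal, whose associated functor is the identity. Thus $\mu(E)\le c\,\norm{E}_G$ for some $c$ and all $E$. Together with \eqref{eq:mu}, this proves the proposition.
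\end{proof}

\subsection{Proof of Theorem \ref{thm:bounded}}
Bounded homomorphisms form a complex vector space, since $\norm{E}_{F\oplus F'}=\norm{E}_F+\norm{E}_{F'}$. By \eqref{eq:positive} and Proposition \ref{prop:heart}, the real and imaginary parts of $Z\circ\pi$ belong to it. \qed

\subsection{Proof of Theorem \ref{thm:alg}}

\subsubsection{Correspondences}\label{sec:corr}
Let $\lambda$ be bounded on $X$, say $\abs{\lambda(E)}\le c\,\norm{E}_F$. Let $Y$ be another variety and $K\in\D(Y\times X)$. Put
\[
  \Phi_K(E)=p_{X*}(p_Y^*E\otimes K)\,,\qquad F'=p_{Y*}(K\otimes p_X^*F)\,.
\]
For $E\in\D(Y)$ the projection formula gives
\[
  \HH^i(X,\Phi_K(E)\otimes F)\cong
  \HH^i(Y\times X,\,p_Y^*E\otimes K\otimes p_X^*F)\cong
  \HH^i(Y,E\otimes F')\,.
\]
Hence $\abs{\lambda(\Phi_K(E))}\le c\,\norm{E}_{F'}$, and $\lambda\circ\Phi_K$ is bounded on $Y$.

By Grothendieck--Riemann--Roch, $\Phi_K$ acts on Chow groups as the correspondence $\ch(K)\cdot p_Y^*\td(Y)$. These classes span $\CH(Y\times X)$ over $\bbQ$, because $\td(Y)$ is invertible. So $\lambda\circ\Gamma_*$ is bounded for every correspondence $\Gamma$. It follows that $\Gamma_*N(Y)\subset N(X)$.

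\subsubsection{The first inclusion}
Let $C$ be a curve and $G=\cO_C\oplus L$, with $L$ very ample. For $M\in\Pic^0(C)$ we have
\[
  h^0(M)\le 1\,,\qquad h^0(M\otimes L)\le\deg L+1\,.
\]
The Euler characteristics of $M$ and $M\otimes L$ do not depend on $M$. Thus $\norm{M}_G$ is bounded independently of $M$.

Now let $\lambda$ be bounded on $C$. Since $\ch(M)=1+c_1(M)$, the map
\[
  \Pic^0(C)\lto\bbC\,,\qquad M\longmapsto\lambda(M)-\lambda(\cO_C)=\lambda(c_1(M))
\]
is a group homomorphism. Its image is a bounded subgroup of $\bbC$ by Lemma \ref{lem:generator}(\ref{item:compare}), hence zero. So zero-cycles of degree zero on $C$ are negligible.

The space $\CH(X)_{\alg}$ is spanned by the images of such cycles under correspondences from curves to $X$ \cite[Example 10.3.2]{Fu}. By \S\ref{sec:corr} it lies in $N(X)$.

\subsubsection{The second inclusion}
For each $F\in\D(X)$ the homomorphism $E\mapsto\chi(X,E\otimes F)$ is bounded by $\norm{E}_F$. By Hirzebruch--Riemann--Roch, the common kernel of these homomorphisms is $\CH(X)_{\num}$. \qed

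\subsection{Zero-cycles and divisors}
A zero-cycle of degree zero is algebraically trivial. A numerically trivial divisor has a nonzero multiple which is algebraically trivial, by Matsusaka's theorem \cite{Mat}. Theorem \ref{thm:alg} therefore gives:

\begin{corollary}\label{cor:easy}
On any variety, numerically trivial zero-cycles and divisors are negligible.
\end{corollary}

\section{Abelian varieties and products of curves}\label{sec:abelian}

\subsection{Beauville's decomposition}\label{sec:beauville}
Let $A$ be an abelian variety of dimension $g$, with dual $\hat A$. For $p+e=g$ and an integer $s$, put
\[
  \CH^p_{(s)}(A)=\{\gamma\in\CH_e(A)\mid [n]_*\gamma=n^{2e+s}\gamma\ \text{ for all } n\neq0\}\,.
\]
Equivalently, $[n]^*\gamma=n^{2p-s}\gamma$. We use two theorems of Beauville \cite{Be}, proved in all characteristics in \cite{DM}. First, $\CH^p(A)$ is the direct sum of finitely many of the spaces $\CH^p_{(s)}(A)$. Second, the Fourier transform, which is a correspondence, restricts to isomorphisms
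\begin{equation}\label{eq:fourier}
  \CH^p_{(s)}(A)\overset{\simeq}{\lto}\CH^{g-p+s}_{(s)}(\hat A)\,.
\end{equation}
We write $\gamma_{(s)}$ for the components of $\gamma\in\CH^p(A)$. Each is obtained from $\gamma$ by applying a polynomial in $[2]_*$. So the components of a numerically trivial class are numerically trivial.

\begin{proposition}\label{prop:abelian}
For all $p$ and all $s>0$, we have $\CH^p_{(s)}(A)\subset N(A)$.
\end{proposition}

\begin{proof}
Choose a symmetric very ample line bundle $L$, so that $[n]^*L\cong L^{n^2}$, and let $G$ be as in \eqref{eq:generator}. Let $\lambda$ be bounded. By Lemma \ref{lem:generator}(\ref{item:compare}) we have $\abs{\lambda(E)}\le c\,\norm{E}_G$ for all $E$.

We argue by induction on $e=g-p\ge0$. It suffices to show that $\lambda([V]_{(s)})=0$ for $s>0$ and every integral closed subscheme $V\subset A$ of dimension $e$.

By the projection formula,
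\[
  \norm{[n]_*\cO_V}_G=\sum_{j=0}^g\sum_i\dim\HH^i\bigl(V,L^{jn^2}|_V\bigr)\,.
\]
The terms with $j=0$ do not depend on $n$. For $j>0$ and large $n$ only $\HH^0$ contributes, and its dimension is the value at $jn^2$ of the Hilbert polynomial of $V$. Therefore
\begin{equation}\label{eq:growth}
  \lambda([n]_*\cO_V)=O(n^{2e})\qquad(n\to\infty)\,.
\end{equation}

We now compute the left side. Write $\ch(\cO_V)=[V]+\sum_{a<e}z_a$ with $z_a\in\CH_a(A)$. The Todd class of $A$ is $1$, so $\ch([n]_*\cO_V)=[n]_*\ch(\cO_V)$. Hence
\[
  \lambda([n]_*\cO_V)=\sum_s n^{2e+s}\,\lambda([V]_{(s)})
  +\sum_{a<e}\sum_s n^{2a+s}\,\lambda\bigl((z_a)_{(s)}\bigr)\,.
\]
By induction only terms with $s\le0$ survive in the double sum, which is empty if $e=0$. So the double sum is $O(n^{2e})$. By \eqref{eq:growth} the first sum is $O(n^{2e})$ as well. It is a Laurent polynomial in $n$, so its coefficients $\lambda([V]_{(s)})$ vanish for $s>0$.
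\end{proof}

\begin{remark}\label{rem:beauville}
For $k=\bbC$, Beauville conjectures that $\CH^p_{(s)}(A)=0$ for $s<0$ and that the cycle class map is injective on $\CH^p_{(0)}(A)$ \cite{Be}. Numerical and homological equivalence agree on $A$ \cite{Li}. So his conjecture and Proposition \ref{prop:abelian} would give $N(A)=\CH(A)_{\num}$ in every dimension.
\end{remark}

\subsection{Proof of Theorem \ref{thm:curves}}
Let $\gamma\in\CH_1(X)$ be numerically trivial. We treat the three cases in turn.

\subsubsection{Abelian varieties}\label{sec:case-abelian}
Let $X=A$. The isomorphism \eqref{eq:fourier} sends $\gamma_{(s)}$ to a numerically trivial class in $\CH^{1+s}_{(s)}(\hat A)$.

For $s<0$ this space is zero: either the codimension is negative, or $s=-1$ and $[n]^*$ acts trivially on $\CH^0(\hat A)$. For $s=0$ we obtain a numerically trivial divisor class fixed by $[-1]^*$. Such a class lies in $\Pic^0(\hat A)\otimes\bbQ$, where $[-1]^*$ acts by $-1$, so it is zero.

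Thus $\gamma=\sum_{s>0}\gamma_{(s)}$, which is negligible by Proposition \ref{prop:abelian}.

\subsubsection{Products of curves}\label{sec:case-product}
Let $C$ be a curve with a point $o$ and Jacobian $J$. Let $\iota\colon C\to J$ be the map $x\mapsto\cO(x-o)$, and let $\cU$ be the universal line bundle on $J\times C$, normalized along $J\times o$. Then
\[
  \Delta_C=(\iota\times\id)^*c_1(\cU)+[C\times o]+[o\times C]\qquad\text{in }\CH^1(C\times C)\,.
\]
Each of the three terms is a correspondence which factors through an abelian variety:
\begin{itemize}
\item the first is $\iota_*$ followed by $c_1(\cU)$;
\item the second is push-forward to a point followed by the inclusion of $o$;
\item the third is restriction to $o$ followed by pull-back to $C$.
\end{itemize}
In each case the first step preserves the dimension of cycles or lowers it by one.

Let $X=C_1\times\dots\times C_r$. The exterior product of these identities has the form
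\[
  \Delta_X=\sum_\alpha b_\alpha\circ a_\alpha\,.
\]
Here $a_\alpha$ is a correspondence from $X$ to an abelian variety $A_\alpha$ which lowers dimension by some $j_\alpha\ge0$, and $b_\alpha$ is a correspondence from $A_\alpha$ to $X$. The class $a_{\alpha*}\gamma$ is numerically trivial of dimension at most one. It is negligible by \S\ref{sec:case-abelian} and Corollary \ref{cor:easy}. By Theorem \ref{thm:alg}, so is $\gamma=\sum_\alpha b_{\alpha*}a_{\alpha*}\gamma$.

\subsubsection{Dominant rational maps}
Let $k=\bbC$, and let $P\dashrightarrow X$ be dominant, with $P$ a product of curves. By Hironaka's theorem there is a surjective morphism $f\colon Y\to X$, where $Y$ is obtained from $P$ by blowing up smooth centers.

Consider one such blow-up $Y''\to Y'$, with connected center $W$ of codimension at least two. The blow-up formula gives
\[
  \CH_1(Y'')\cong\CH_1(Y')\oplus\CH_0(W)\,,
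\]
and the inclusions and projections are induced by correspondences. Suppose that numerically trivial one-cycles on $Y'$ are negligible. Then the same holds on $Y''$, by Corollary \ref{cor:easy} and Theorem \ref{thm:alg}. Starting from \S\ref{sec:case-product}, we conclude that it holds on $Y$.

Let $h$ be an ample class on $Y$ and $d=\dim Y-\dim X$. Then $f_*(h^d)=m[X]$ with $m>0$, so
\[
  \gamma=\tfrac1m\,f_*(h^d\cdot f^*\gamma)\,.
\]
The class $h^d\cdot f^*\gamma$ is a numerically trivial one-cycle on $Y$. It is negligible, and hence so is $\gamma$. \qed

\section{Decomposition of the diagonal}\label{sec:diagonal}

\subsection{Varieties with few zero-cycles}
We use the following theorem of Bloch--Srinivas \cite[Proposition 1]{BS}. Let $k=\bbC$, and suppose that $\CH_0(X)$ is supported on a closed subset $S\subset X$. Then
\begin{equation}\label{eq:BS}
  \Delta_X=\Gamma_1+\Gamma_2\qquad\text{in }\CH^{\dim X}(X\times X)\,,
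\end{equation}
where $\Gamma_1$ is supported on $X\times S$, and $\Gamma_2$ is supported on $D\times X$ for some divisor $D\subset X$.

\begin{proposition}\label{prop:BS}
Let $k=\bbC$. If $\CH_0(X)$ is supported on a closed subset of dimension at most two, then numerically trivial cycles on $X$ of dimension one or of codimension two are negligible.
\end{proposition}

\begin{proof}
The argument is that of \cite[Theorem 1]{BS}. Let $i\colon\tilde S\to X$ and $j\colon\tilde D\to X$ be the disjoint unions of resolutions of the components of $S$ and $D$. Since coefficients are rational, $\Gamma_1$ and $\Gamma_2$ lift to cycles $\tilde\Gamma_1$ on $X\times\tilde S$ and $\tilde\Gamma_2$ on $\tilde D\times X$. By Corollary \ref{cor:easy}, every numerically trivial cycle on a component of $\tilde S$ is negligible.

Let $\gamma$ be numerically trivial. If it has dimension one, \eqref{eq:BS} gives
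\[
  \gamma=i_*(\tilde\Gamma_{1*}\gamma)+\tilde\Gamma_{2*}(j^*\gamma)\,.
\]
Here $\tilde\Gamma_{1*}\gamma$ is a numerically trivial cycle on $\tilde S$, and $j^*\gamma$ is a numerically trivial zero-cycle on $\tilde D$.

If $\gamma$ has codimension two, the transpose of \eqref{eq:BS} gives
\[
  \gamma=\tilde\Gamma_1^*(i^*\gamma)+j_*(\tilde\Gamma_2^*\gamma)\,.
\]
Here $i^*\gamma$ is a numerically trivial cycle on $\tilde S$, and $\tilde\Gamma_2^*\gamma$ is a numerically trivial divisor on $\tilde D$.

In both cases $\gamma$ is negligible by Corollary \ref{cor:easy} and Theorem \ref{thm:alg}.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
We first show that $N(X)=\CH(X)_{\num}$ in each case. By Corollary \ref{cor:easy}, only cycles of dimension $e$ with $1\le e\le\dim X-2$ need to be considered.

In case (i) there are none. In case (ii), and in case (iii) when $X$ is dominated by a product of curves, they are one-cycles and Theorem \ref{thm:curves} applies. The zero-cycles of a uniruled threefold are supported on a surface, and those of a rationally connected variety on a point. So Proposition \ref{prop:BS} covers the rest of (iii), as well as (iv).

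Now let $Z$ be the central charge of a stability condition on $\cT$. Let $v\in K_0(\cT)$ satisfy $\chi(T,v)=0$ for all $T\in\cT$. By adjunction,
\[
  \chi(F,v)=\chi(\pi F,v)=0\qquad\text{for all }F\in\D(X)\,.
\]
Hence $\ch(v)\in\CH(X)_{\num}=N(X)$. Since $Z\circ\pi$ is bounded by Theorem \ref{thm:bounded}, we get $Z(v)=Z(\pi v)=0$. \qed

\begin{remark}
Admissibility cannot be dropped, even for central charges which factor through $K_0(X)$. Let $X$ be a complex abelian surface with ample class $h$, and let $\lambda\colon\Pic(X)\to\bbR$ be a homomorphism which is nonzero on $\Pic^0(X)$. On torsion sheaves put
\[
  Z(E)=-\chi(E)+\lambda(\det E)+i\,h\cdot c_1(E)\,.
\]
This is a stability function on a noetherian abelian category. In a descending chain of subsheaves the associated one-cycle is eventually constant. From then on $\chi$ does not increase, so neither does the phase. By \cite[Propositions 2.4 and 5.3]{Br}, $Z$ defines a stability condition on the subcategory of $\D(X)$ formed by the complexes with torsion cohomology. Its central charge is not invariant under algebraic equivalence.
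\end{remark}

\section{Spaces of stability conditions}\label{sec:stab}

\subsection{Finite dimensionality}
Let $\Stab(\cT)$ be the space of all locally finite stability conditions on $\cT$, with central charges defined on the whole of $K_0(\cT)$. Bridgeland's theorem \cite[Theorem 1.2]{Br} attaches to each connected component $\Sigma$ a linear subspace $V(\Sigma)\subset\Hom(K_0(\cT),\bbC)$ with a linear topology. The central charge is a local homeomorphism $\Sigma\to V(\Sigma)$.

\begin{corollary}
In each case of Theorem \ref{Main}, $\Stab(\cT)$ coincides with the space of numerical locally finite stability conditions. Each of its components is a complex manifold of finite dimension. If $C$ is a complex curve of positive genus, then $\Stab(\D(C))$ is a single free orbit of $\widetilde{\mathrm{GL}}{}^+_2(\bbR)$.
\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{Main}. The second follows from \cite[Corollary 1.3]{Br}, because the numerical Grothendieck group has finite rank. For numerical conditions, the last assertion is \cite[Theorem 9.1]{Br} in genus one and \cite[Theorem 2.7]{Mac} in general.
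\end{proof}

\subsection{A partial converse}
In the presence of a mass--Hom bound, boundedness is the only linear condition satisfied by central charges. We state the hypothesis in the form that we use.

\begin{proposition}
Let $G$ be as in \eqref{eq:generator}. Suppose that $\D(X)$ has a locally finite stability condition $(Z,\cP)$ and that, for some $c>0$,
\[
  \norm{E}_G\le c\,\abs{Z(E)}\qquad\text{for all semistable }E\,.
\]
Then the central charges of stability conditions on $\D(X)$ span the space of bounded homomorphisms. In particular, all of them are numerical if and only if $N(X)=\CH(X)_{\num}$.
\end{proposition}

\begin{proof}
By \cite[Theorem 7.1]{Br} there is $\delta>0$ with the following property. If $W\colon K_0(X)\to\bbC$ satisfies $\abs{W(E)-Z(E)}<\delta\,\abs{Z(E)}$ for all nonzero semistable $E$, then $W$ is the central charge of a stability condition.

Let $\lambda$ be bounded. By Lemma \ref{lem:generator}(\ref{item:compare}) and the hypothesis, $\abs{\lambda(E)}\le c'\abs{Z(E)}$ for all semistable $E$. So $Z+\epsilon\lambda$ is a central charge for small $\epsilon>0$, and $\lambda$ lies in the span of two central charges. The opposite inclusion is Theorem \ref{thm:bounded}.
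\end{proof}

\end{document}
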